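\documentclass{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\Lbar}{\overline{L}}
\newcommand{\perf}{^{\mathrm{perf}}}
\newcommand{\sep}{^{\mathrm{sep}}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\bfc}{\boldsymbol{c}}
\newcommand{\bfd}{\boldsymbol{d}}
\newcommand{\res}{\mathord{\upharpoonright}}
\newcommand{\gen}[1]{\overline{\langle #1\rangle}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fit}{Fit}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}

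\begin{document}

\title[Absolute Galois groups without their topology]{Absolute Galois groups\\without their topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By theorems of Neukirch, Uchida, and Pop, an infinite finitely generated field $K$ is determined, up to perfect closure, by its absolute Galois group $G_K$ together with the Krull topology. We show that the topology is redundant. Every abstract isomorphism between two such groups comes from an isomorphism of fields, and a single first-order sentence in the language of groups characterizes $G_K$ among all profinite groups. In particular, number fields with elementarily equivalent absolute Galois groups are isomorphic. These results rest on two general theorems: abstract isomorphisms of profinite groups are continuous modulo Fitting subgroups, and one formula with four parameters defines precisely the open subsets of the absolute Galois group of every Hilbertian field. We also prove that the countable group of $\bfd$-computable elements of $G_K$ determines both the perfect closure of $K$ and the Turing degree $\bfd$, answering a question of Miller.
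\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

The absolute Galois group $G_K$ of a number field $K$ determines $K$. This is the Neukirch--Uchida theorem, which Uchida extended to global function fields and Pop to all infinite finitely generated fields, settling Grothendieck's birational anabelian conjecture. (The precise statement is Theorem \ref{thm:Pop} in the Appendix.) These theorems concern $G_K$ as a topological group. Their proofs work with its open subgroups, which represent the finite extensions of $K$.

In \cite{Mi}, Miller proposed studying $G_{\Q}$ as a first-order structure in the pure language of groups, along with its countable subgroups $\Aut_{\bfd}(\Qbar)$ of $\bfd$-computable automorphisms. That language does not mention the topology, and there is reason to fear that much has been lost. For instance, $G_{\Q}$ maps onto $(\Z/2\Z)^\omega$, so it has $2^{2^{\aleph_0}}$ subgroups of index $2$, of which only countably many correspond to quadratic fields. The basic problem is therefore to find out how much arithmetic remains in the abstract group, in its first-order theory, and in its computable part.

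We will show that in each case the whole field remains. Let $K$ and $L$ be infinite finitely generated fields, and let $\bfd$ be a Turing degree. Then \emph{the following are equivalent}:
\begin{itemize}
\item $K$ and $L$ have isomorphic perfect closures (in characteristic $0$, $K\cong L$);
\item $G_K$ and $G_L$ are isomorphic as abstract groups;
\item $G_K$ and $G_L$ are elementarily equivalent in the language of groups;
\item the $\bfd$-computable elements of $G_K$ and of $G_L$ form isomorphic groups.
\end{itemize}
Each implication back to the field has a sharper form. Every abstract isomorphism $G_K\to G_L$ is induced by a field isomorphism (Corollary \ref{cor:abstract}). One sentence suffices to distinguish $G_K$ from all other profinite groups (Theorem \ref{thm:main}). Finally, the group of $\bfd$-computable elements determines $\bfd$ as well as the field (Theorem \ref{thm:ideals}). The last result answers Miller's question \cite[\S7]{Mi} of how the groups $\Aut_{\bfd}(\Qbar)$ vary with $\bfd$: no two of them are isomorphic.

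We take the topological anabelian theorem as given, and our work lies in recovering the topology. This is done in two ways, neither of which is limited to finitely generated fields. Section \ref{sec:continuity} shows that an abstract isomorphism between \emph{arbitrary} profinite groups is continuous modulo their Fitting subgroups. This also removes the continuity hypothesis from the anabelian theorem for hyperbolic curves over number fields. Section \ref{sec:definability} gives a single formula whose instances define exactly the open subsets of $G_K$, for every Hilbertian field $K$, of any characteristic and cardinality. The only field theory needed for this is a supply of wreath products as Galois groups, provided in Section \ref{sec:presentation}. Sections \ref{sec:sentence} and \ref{sec:ideals} then treat the characterizing sentence and the computable subgroups.

The closest earlier results mostly concern much smaller groups. Nikolov and Segal \cite{NS} proved that finitely generated profinite groups are strongly complete, meaning that all subgroups of finite index are open. Jarden and Lubotzky \cite{JL} deduced that such a group is determined among profinite groups by its theory, and Helbig \cite{He} extended this to all strongly complete groups. Ben Porath and Shusterman \cite{BS} gave an example determined by its theory despite having infinitely many open subgroups of index $2$. Nies, Segal, and Tent \cite{NST} found families of profinite groups determined by a single sentence, among them the affine group over $\mathbb{F}_p[[t]]$, which is not finitely generated. None of these results applies to the groups $G_K$ considered here. In the model theory of fields it has been customary, since Cherlin, van den Dries, and Macintyre \cite{CDM}, to replace $G_K$ by its system of finite continuous quotients, so that the topology is part of the data. Block \cite{Bl} has continued Miller's study for general profinite permutation groups.

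Three further debts should be recorded. The first step in Section \ref{sec:continuity}, that abstract isomorphisms of profinite groups preserve Sylow subgroups, is due to Bar-On and Nikolov \cite[Theorem 21]{BN}. We reprove it because we also need it for certain dense subgroups. Using an interpreted copy of arithmetic to describe a structure in one sentence is an established method; see Khelif \cite{Kh}. And the recovery of $\bfd$ in Section \ref{sec:ideals} has a precedent in Morozov's theorem \cite{Mor} on the group of all $\bfd$-computable permutations of $\omega$.

The results that we use without proof are collected in the Appendix (Section \ref{sec:appendix}). Neither the Nikolov--Segal theorem nor the classification of finite simple groups is among them.

\section{Presenting $G_K$}
\label{sec:presentation}

For a field $K$ with algebraic closure $\Kbar$, we write $G_K=\Aut(\Kbar/K)$ and identify this group with $\Gal(K\sep/K)$. Its fixed field in $\Kbar$ is the perfect closure $K\perf$. An \emph{abstract} isomorphism is a group isomorphism that is not assumed continuous. Our conventions are $x^g=g^{-1}xg$ and $[x,y]=x^{-1}x^y$.

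We will approximate $G_K$ by finite quotients of a special shape. In this article the word ``component'' has the following narrow meaning.

\begin{defn}
\label{defn:component}
A \emph{component} of a group $Q$ is a subgroup $S\cong\Alt(5)$ such that
\begin{itemize}
\item every conjugate of $S$ other than $S$ itself centralizes $S$; and
\item no nontrivial element of $Q$ centralizes all the conjugates of $S$.
\end{itemize}
\end{defn}

Note that this is a first-order condition on the sixty elements of $S$.

\begin{lemma}
\label{lemma:component}
Let $Q$ be a profinite group with a component $S$. Then $Q$ is finite, and its components are just the conjugates $S_1,\ldots,S_m$ of $S$. They generate their direct product $M$, which has trivial centralizer and is contained in every nontrivial normal subgroup of $Q$. An element $x\in Q$ lies in $M$ if and only if for each $i$ there is an $s_i\in S_i$ such that $xs_i^{-1}$ centralizes $S_i$.
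\end{lemma}

\begin{proof}
Choose an open normal subgroup $W$ with $W\cap S=1$. For $w\in W$, the groups $S$ and $S^w$ have the same nonabelian image in $Q/W$, so they do not centralize each other. Hence $S^w=S$, and $[S,w]\subseteq S\cap W=1$. Thus $W$ centralizes $S$. Being normal, it centralizes every conjugate of $S$. So $W=1$ and $Q$ is finite.

The $S_i$ are centerless and commute pairwise, so their product $M$ is direct. Its centralizer is trivial by definition. The normal subgroups of $M$ are its subproducts, and $Q$ permutes the factors transitively, so $M$ is a minimal normal subgroup of $Q$. A normal subgroup not containing $M$ therefore meets $M$ trivially, centralizes $M$, and is trivial. It follows that $M$ does not depend on $S$, and that every component is one of its simple factors. Finally, given $s_1,\ldots,s_m$ as in the statement, $x(s_1\cdots s_m)^{-1}$ centralizes $M$, so $x\in M$. The converse is clear.
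\end{proof}

\begin{defn}
\label{defn:marker}
A \emph{marker} in a profinite group $G$ is a closed normal subgroup $U$ such that $G/U$ has a component. We write $M_U$ for the product of the components of $G/U$. The group $G$ permutes these components transitively by conjugation. If the stabilizer of each component is the open normal subgroup $V$, then $U$ is a \emph{marker for $V$}. We call $G$ \emph{well marked} if every open normal subgroup has infinitely many markers.
\end{defn}

Markers are open, by Lemma \ref{lemma:component}. If $U$ is a marker for $V$, then $U\subseteq V$ and $M_U\subseteq V/U$, and $G/V$ acts simply transitively on the components of $G/U$. So a well-marked group is infinite, and its markers form a neighborhood base at $1$.

The next proof is the usual realization of wreath products over Hilbertian fields (compare \cite[Chapter 13]{FJ}).

\begin{prop}
\label{prop:marked}
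If $K$ is Hilbertian, then $G_K$ is well marked.
\end{prop}

\begin{proof}
Let $V=G_E$, where $E/K$ is a finite Galois extension with group $\Gamma$ and basis $c_1,\ldots,c_m$. Fix $r\geq1$, and take indeterminates $t_{ijk}$ for $1\leq i\leq5$, $1\leq j\leq m$, and $1\leq k\leq r$. For $\gamma\in\Gamma$, put
$$u_{i\gamma k}=\sum_j\gamma(c_j)t_{ijk}\qquad\text{and}\qquad f_{\gamma k}=X^5+\sum_i u_{i\gamma k}X^{5-i}.$$
The matrix $(\gamma(c_j))$ is invertible, so the $u_{i\gamma k}$ are algebraically independent generators of $E(\vec t\,)$ over $E$. The product $f$ of all the $f_{\gamma k}$ is therefore separable, with Galois group $\Sym(5)^{mr}$ over $E(\vec t\,)$. By Theorem \ref{thm:Hilbert}, there is a tuple $\vec a$ from $K$ such that $f(\vec a,X)$ is separable and has the same Galois group over $E$. Let $R_{\gamma k}$ be the set of roots of $f_{\gamma k}(\vec a,X)$. These five-element sets are disjoint, and $V$ induces on their union the full group $\prod_{\gamma,k}\Sym(R_{\gamma k})$. Since $\vec a$ comes from $K$, each $g\in G_K$ maps $R_{\gamma k}$ onto $R_{\delta k}$, where $\delta=(g\res E)\circ\gamma$.

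Let $U_k$ be the kernel of the action of $G_K$ on $\bigcup_\gamma R_{\gamma k}$. In $G_K/U_k$, the groups $\Alt(R_{\gamma k})$ for $\gamma\in\Gamma$ form a conjugacy class of pairwise commuting subgroups, each with stabilizer $V$. A permutation centralizing all of them preserves each $R_{\gamma k}$, and then must be trivial on it. Thus $U_1,\ldots,U_r$ are markers for $V$. They are distinct, because $V$ induces the full product above, and $r$ was arbitrary.
\end{proof}

An infinite finitely generated field $K$ is Hilbertian, and its absolute Galois group also has an effective presentation, just like that of $G_{\Q}$ in \cite[\S2]{Mi}. Fix a computable presentation of $\Kbar$. Using the splitting algorithms recalled in Subsection \ref{subsec:computability}, we obtain a computable tower
$$K=F_0\subsetneq F_1\subsetneq F_2\subsetneq\cdots$$
of finite Galois extensions of $K$ with union $K\sep$, each given by a primitive element and its minimal polynomial. The groups $\Gamma_n=\Gal(F_n/K)$ and the restriction maps between them are computable uniformly in $n$. Thus $G_K$ is \emph{recursively profinite} in the sense of La Roche \cite{LR}: it is the inverse limit of a computable sequence of finite groups and surjections. An automorphism $g\in G_K$ has the same Turing degree as the sequence $(g\res F_n)_{n\in\omega}$. (In characteristic $p$, this uses the uniqueness of $p$-th roots in $\Kbar$.)

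\section{Sylow subgroups and continuity}
\label{sec:continuity}

For an element $x$ of a profinite group $G$, the group $\gen{x}$ is the product of its Sylow subgroups. Let $x_p$ be the coordinate of $x$ at the prime $p$. We call $x$ a \emph{$p$-element} if $x_p=x$, and a \emph{$p'$-element} if $x_p=1$. The intersection $O_p(G)$ of the Sylow $p$-subgroups of $G$ is its largest closed normal pro-$p$ subgroup. The \emph{Fitting subgroup} $\Fit(G)$ is the closed subgroup generated by all the $O_p(G)$.

In Section \ref{sec:ideals} we will need the argument of this section for groups of computable automorphisms, which are not compact. We therefore isolate the properties that it uses.

\begin{defn}
\label{defn:complete}
A dense subgroup $A$ of a profinite group $G$ is \emph{Sylow-complete} if the following hold for every prime $p$.
\begin{enumerate}
\item For each $x\in A$ we have $x_p\in A$. If $x\in A$ is a $p'$-element, then its unique $p$-th root in $\gen{x}$ also lies in $A$.
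\item There is a Sylow $p$-subgroup $P$ of $G$ such that $A\cap P$ is dense in $P$, every $p$-element of $A$ is conjugate in $A$ to an element of $P$, and $G=N_A(P\cap V)\,V$ for every open normal subgroup $V$ of $G$.
\end{enumerate}
\end{defn}

Here $N_A$ denotes the normalizer in $A$. By Theorem \ref{thm:Sylow}, $G$ is Sylow-complete in itself.

\begin{prop}
\label{prop:continuity}
Let $A$ and $B$ be Sylow-complete subgroups of the profinite groups $G$ and $H$, and let $\alpha:A\to B$ be an abstract isomorphism. If $U$ is an open normal subgroup of $G$ containing $\Fit(G)$, then $\alpha(A\cap U)$ is open in $B$.
\end{prop}

\begin{proof}
An element of $A$ is a $p'$-element if and only if it has a $p^k$-th root in $A$ for every $k$. Indeed, one direction follows from (1). For the other, in a finite group all $p^k$-th powers have order prime to $p$ once $k$ is large. The same holds in $B$. Hence $\alpha$ and $\alpha^{-1}$ preserve $p'$-elements. They also preserve $p$-elements, since these are the elements that are $q'$-elements for all primes $q\neq p$.

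Call a subgroup, closed or not, a \emph{$p$-subgroup} if it consists of $p$-elements. The closure of a $p$-subgroup is pro-$p$, so every maximal $p$-subgroup of $B$ is closed in $B$. Fix $p$, and let $P\leq G$ be as in (2). The closure of any $p$-subgroup containing $A\cap P$ contains $P$, and so equals $P$. Thus $A\cap P$ is a maximal $p$-subgroup of $A$, as are its conjugates in $A$. We conclude that
\begin{equation}
\label{eq:closed}
\alpha(A\cap P^a)\text{ is closed in $B$, for every }a\in A.
\end{equation}

Next we find an open normal subgroup $V\subseteq U$ with $O_p(G/V)=1$. For each open normal $N$, let $N^*$ be the preimage in $G$ of $O_p(G/N)$, so that $O_p(G/N^*)=1$. The map $N\mapsto N^*$ preserves inclusion, so the groups $N^*$ form a downward directed family. Their intersection is a normal pro-$p$ subgroup, and hence lies in $U$. By compactness, some $N^*$ lies in $U$. Let this be $V$.

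Consider
$$D=\bigcap\{P^a:a\in N_A(P\cap V)\}.$$
Clearly $P\cap V\subseteq D\subseteq P$. The group $N_A(P\cap V)$ normalizes $D$ and maps onto $G/V$, so the image of $D$ in $G/V$ is a normal $p$-subgroup. That image is trivial, and so $D=P\cap V$. By \eqref{eq:closed}, $\alpha(A\cap P\cap V)$ is closed in $B$. It has finite index in $\alpha(A\cap P)$, and is therefore open in that group. Thus $H$ has an open normal subgroup $W_p$ with
$$\alpha(A\cap P)\cap W_p\subseteq\alpha(A\cap U).$$
If $y$ is any $p$-element of $B\cap W_p$, then (2), applied to $\alpha^{-1}(y)$, shows that some $B$-conjugate of $y$ lies in the left-hand side. The right-hand side is normal in $B$, so it contains $y$.

Finally, let $\pi$ be the finite set of primes dividing $[G:U]$, and let $W=\bigcap_{p\in\pi}W_p$. Given $y\in B\cap W$, write $y=y'\prod_{p\in\pi}y_p$. Each $y_p$ lies in $B\cap W$, hence in $\alpha(A\cap U)$. The element $y'\in B$ is a $p'$-element for every $p\in\pi$, and therefore so is $\alpha^{-1}(y')$, which must then be trivial in $G/U$. Hence $B\cap W\subseteq\alpha(A\cap U)$.
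\end{proof}

\begin{thm}
\label{thm:Fitting}
Every abstract isomorphism $\alpha:G\to H$ of profinite groups maps $\Fit(G)$ onto $\Fit(H)$ and induces a homeomorphism $G/\Fit(G)\to H/\Fit(H)$. In particular, if $\Fit(G)=1$, then $\alpha$ is a homeomorphism.
\end{thm}

\begin{proof}
The Sylow $p$-subgroups are exactly the maximal $p$-subgroups in the sense of the preceding proof, so $\alpha(O_p(G))=O_p(H)$. If $U\supseteq\Fit(G)$ is open and normal, then $\alpha(U)$ is open by Proposition \ref{prop:continuity}. It contains every $O_p(H)$, hence contains $\Fit(H)$. By symmetry, $\alpha$ gives a bijection between the open normal subgroups containing $\Fit(G)$ and those containing $\Fit(H)$. The intersections of these two families are $\Fit(G)$ and $\Fit(H)$, and the theorem follows.
\end{proof}

The Fitting subgroups cannot be omitted. Abelian pro-$p$ groups can be abstractly isomorphic without being topologically isomorphic at all \cite{Ki}.

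\begin{cor}
\label{cor:abstract}
If $K$ is Hilbertian, then $\Fit(G_K)=1$, and every abstract isomorphism from $G_K$ onto a profinite group is a homeomorphism. If $K$ and $L$ are infinite finitely generated fields, then every abstract isomorphism $G_K\to G_L$ has the form $g\mapsto\tau g\tau^{-1}$, for a field isomorphism $\tau:\Kbar\to\Lbar$ with $\tau(K\perf)=L\perf$.
\end{cor}

\begin{proof}
For a marker $U$, the image of $O_p(G_K)$ in $G_K/U$ cannot contain $M_U$, so it is trivial by Lemma \ref{lemma:component}. The markers have trivial intersection by Proposition \ref{prop:marked}. Hence $\Fit(G_K)=1$. Now apply Theorems \ref{thm:Fitting} and \ref{thm:Pop}.
\end{proof}

The same reasoning applies to curves.

\begin{cor}
\label{cor:curves}
Let $X$ and $Y$ be hyperbolic curves over number fields. Every abstract isomorphism between their \'etale fundamental groups is induced, up to an inner automorphism, by an isomorphism of schemes $X\to Y$.
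\end{cor}

\begin{proof}
By Theorems \ref{thm:Fitting} and \ref{thm:curves}, it suffices to show that $N=O_p(\pi_1(X))$ is trivial for each $p$. Let $K$ be the base field of $X$. The image of $N$ in $G_K$ is trivial by Corollary \ref{cor:abstract}. So $N$ lies in the geometric fundamental group $\Delta$, the profinite completion of the fundamental group of the surface $X(\mathbb{C})$.

Let $V$ be open and normal in $\Delta$, corresponding to a finite cover $Z\to X(\mathbb{C})$, and take a prime $\ell\neq p$. Since $[N,V]$ lies in the pro-$p$ group $N\cap V$, the group $N$ acts trivially on the maximal abelian pro-$\ell$ quotient $H_1(Z,\Z_\ell)$ of $V$. But $\Delta/V$ acts faithfully there. Indeed, a nontrivial deck transformation has Lefschetz number $0$, whereas one acting trivially on $H_1$ would have Lefschetz number equal to the Euler characteristic of $Z$, which is negative. So $N\subseteq V$ for every $V$.
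\end{proof}

\section{Definable sets for $G_K$}
\label{sec:definability}

The argument of Section \ref{sec:continuity} is far from first-order. It quantifies over Sylow subgroups and over roots of every order, and the number of primes involved grows with $U$. Markers allow us to avoid all three difficulties. Only the primes $2$, $3$, and $5$ will matter, and the property of being a pro-$p$ group will be replaced by the solvability of a single equation.

\begin{lemma}
\label{lemma:equation}
In a pro-$p$ group, the equation $z=t[z,u]$ has a solution $z$ for all $t$ and $u$. In $\Alt(5)$, there are $t$ and $u$ for which it has none.
\end{lemma}

\begin{proof}
For the first claim it suffices, by compactness, to consider a finite $p$-group. Let $f(z)=t[z,u]$. If $z$ and $z'$ agree modulo some term of the lower central series, then $f(z)$ and $f(z')$ agree modulo the next term. So some iterate of $f$ is constant, and its value is a fixed point of $f$.

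In $\Alt(5)$, take $u=(1\,2)(4\,5)$. It inverts $c=(1\,2\,3)$, so $[c,u]=c^{-2}=c$. The map $z\mapsto z[z,u]^{-1}$ thus sends both $1$ and $c$ to $1$, and so it is not surjective. Take $t$ outside its image.
\end{proof}

We now define three positive formulas. Let $\vec b$ be a $60$-tuple of variables, and let $T(y,\vec b)$ be the finite set of all terms that are products of at most $60$ factors of the form $[y,b]^{b'}$, with $b$ and $b'$ entries of $\vec b$. Set
$$\kappa(y;\vec b):\qquad\bigwedge_{t,u\in T(y,\vec b)}\exists z\ \ z=t[z,u].$$
Next, with three such tuples $\vec b_2,\vec b_3,\vec b_5$, let $\lambda(w)$ be the formula saying that there exist $v,w_2,w_3,w_5,g_2,g_3,g_5$ such that
$$w=w_2w_3w_5v^{60}\ \ \&\ \ [w,v]=1\ \ \&\ \bigwedge_{p\in\{2,3,5\}}\Big([w,w_p]=1\ \ \&\ \ \kappa(w_p^{g_p};\vec b_p)\Big).$$
Finally, with one more variable $s$, write $\vec a=(s,\vec b_2,\vec b_3,\vec b_5)$ and set
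$$\theta(x;\vec a):\qquad\forall g\,\forall h\ \ \lambda\big([[x,s^g],s^h]\big).$$

\begin{prop}
\label{prop:theta}
For every marker $U$ in a profinite group $G$, there is a tuple $\vec a$ from $G$ such that $\theta(x;\vec a)$ defines $U$.
\end{prop}

\begin{proof}
Bars will denote images in $G/U$. Write $M=M_U=S_1\times\cdots\times S_m$, with projections $\pi_i:M\to S_i$. Let $D\leq M$ be a diagonal copy of $\Alt(5)$, so that $\pi_i(D)=S_i$ for every $i$. For $p\in\{2,3,5\}$, let $P_p$ be a Sylow $p$-subgroup of $U$. Since $G=N_G(P_p)U$, we may choose $\vec b_p$ to consist of elements of $N_G(P_p)$ whose images enumerate $D$. Choose $s$ with $1\neq\bar s\in S_1$. We establish three claims.

\emph{First, every $w\in U$ satisfies $\lambda$.} Let $w_2,w_3,w_5$ be the coordinates of $w$ at these primes. The remaining factor of $w$ is a $60$-th power of some $v\in\gen{w}$. All four elements commute with $w$. As $w_p$ is a $p$-element of $U$, some conjugate $y=w_p^{g_p}$ lies in $P_p$. The entries of $\vec b_p$ normalize $P_p$, so every term in $T(y,\vec b_p)$ takes its value in $P_p$. Now $\kappa(y;\vec b_p)$ holds by Lemma \ref{lemma:equation}.

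\emph{Second, if $y\in G$ satisfies $\kappa(y;\vec b_p)$, then $\bar y$ centralizes $D$.} Since $M$ is normal and contains $D$, every term in $T(y,\vec b_p)$ has its image in $M$. Suppose that $\pi_i([\bar y,\bar b])\neq1$ for some $i$ and some entry $b$ of $\vec b_p$. As $b'$ runs through $\vec b_p$, the elements $\pi_i([\bar y,\bar b]^{\bar b'})$ run through a nontrivial conjugacy class of $S_i$. This class generates $S_i$, which has order $60$, so every element of $S_i$ is a product of at most $60$ of its members. Hence there are $t,u\in T(y,\vec b_p)$ for which the equation $z=\pi_i(\bar t)[z,\pi_i(\bar u)]$ has no solution in $S_i$. On the other hand, $\kappa$ provides a $z\in G$ with $z=t[z,u]$. As $\bar t$ and $\bar u$ lie in the normal subgroup $M$, this equation forces $\bar z\in M$. Applying $\pi_i$ gives a contradiction.

\emph{Third, if $w$ satisfies $\lambda$ and $\bar w$ lies in a component $S_i$, then $\bar w=1$.} Suppose that $\bar w\neq1$, and take witnesses for $\lambda(w)$. Distinct components meet trivially, so every element commuting with $\bar w$ normalizes $S_i$. This applies to $\bar v$ and to each $\bar w_p$. Since $\Aut(S_i)\cong\Sym(5)$ has exponent $60$, the element $\bar v^{60}$ centralizes $S_i$. Now fix $p$, and put $y=w_p^{g_p}$ and $S_j=S_i^{\bar g_p}$. Then $\bar y$ normalizes $S_j$ and permutes the other components, so conjugation by $\bar y$ commutes with $\pi_j$. By the second claim $\bar y$ centralizes $D$, and hence it centralizes $\pi_j(D)=S_j$. That is, $\bar w_p$ centralizes $S_i$. But then $\bar w=\bar w_2\bar w_3\bar w_5\bar v^{60}$ is central in $S_i$, which is impossible.

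If $x\in U$, then every $[[x,s^g],s^h]$ lies in $U$, and $\theta(x;\vec a)$ holds by the first claim. Conversely, assume $\theta(x;\vec a)$. Fix $g$, and let $c=[\bar x,\bar s^{\bar g}]\in M$. For every $h$, the commutator $[c,\bar s^{\bar h}]$ lies in the component $S_1^{\bar h}$, so it is trivial by the third claim. The conjugates of $\bar s$ generate $M$, which has trivial centralizer, so $c=1$. Since this holds for every $g$, the same reasoning gives $\bar x=1$.
\end{proof}

We can also recognize the correct parameters. In any profinite group a positive formula defines a closed set, because closed sets are preserved by finite unions, by intersections, and by projections along compact factors. (For $G_{\Q}$, an effective form of this is \cite[Theorem 5.1]{Mi}.) Let $\mu(\vec a,\vec e\,)$, with $\vec e$ a $60$-tuple, be the formula saying that $\theta(x;\vec a)$ defines a normal subgroup $U$ and that the images of $\vec e$ form a component of $G/U$. Whenever $\mu$ holds in a profinite group, $U$ is closed and is therefore a marker. By Proposition \ref{prop:theta}, every marker and every component of its quotient arises in this way. So we may \emph{quantify over markers and their components} in first-order formulas, with the intended meaning in every profinite group. By the last part of Lemma \ref{lemma:component}, we may also express membership in $M_U$.

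To pass from markers to arbitrary open sets, we will make a pair of group elements select one component from each of infinitely many quotients.

\begin{defn}
\label{defn:C}
Let $Q$ be a finite group with a component, let $M$ be the product of its components, and let $h\in Q$. Then $\CC(h)$ is the set of those components $S$ for which some involution in $M$ commutes with $h$ but does not centralize $S$. For a marker $U$ in $G$ and elements $h,k\in G$, write
$$\CC_U(h)=\CC(hU)\qquad\text{and}\qquad\CC_U(h,k)=\CC_U(h)\cap\CC_U(k).$$
\end{defn}

The relation $S\in\CC_U(h,k)$ is first-order, by the preceding discussion.

\begin{lemma}
\label{lemma:adjust}
Let $Q$ and $M$ be as in Definition \ref{defn:C}, let $p\in\{3,5\}$, and let $h\in Q$ be a $p$-element. For every $h$-invariant set $\XX$ of components, there is a $p$-element $h'\in Mh$ with $\CC(h')=\XX$.
\end{lemma}

\begin{proof}
Choose one component $S$ from each orbit of $\langle h\rangle$, and let $r=r_S$ be the length of its orbit, a power of $p$. We take $h'=(\prod_S s_S)h$, for elements $s_S\in S$ to be specified. Then $h'$ permutes the components just as $h$ does. For $a=\prod_S s_S$ we have
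$$(h')^{r}=a\cdot a^{h^{-1}}\cdots a^{h^{-(r-1)}}\cdot h^r,$$
and the factors $a^{h^{-j}}$ with $0<j<r$ have trivial coordinate in $S$. So $(h')^r$ acts on $S$ as $s_Sh^r$ does. The automorphism of $S$ induced by $h^r$ has odd order, hence is inner. We may therefore choose $s_S$ so that $(h')^r$ acts on $S$ trivially if $S\in\XX$, and as an inner automorphism of order $p$ otherwise. Then $(h')^{p^n}$ centralizes $M$ for large $n$, so $h'$ is a $p$-element.

An element of $M$ commuting with $h'$ is determined by its coordinates at the chosen components $S$, the other coordinates being their conjugates under powers of $h'$. The coordinate at $S$ may be any element of the centralizer of $(h')^r$ in $S$. That centralizer is all of $S$ if $S\in\XX$, and has order $p$ otherwise. It contains an involution in the first case only, so $\CC(h')=\XX$.
\end{proof}

A single element $h$ can select only unions of its own orbits, which is why we use two primes. Suppose that $U$ is a marker for $V$, that $h$ is a $3$-element, and that $k$ is a $5$-element. Since $G/V$ acts freely on the components, and $\langle hV\rangle\cap\langle kV\rangle=1$, every component $S$ satisfies
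\begin{equation}
\label{eq:orbits}
\{S^{h^i}:i\in\Z\}\cap\{S^{k^i}:i\in\Z\}=\{S\}.
\end{equation}

\begin{lemma}
\label{lemma:select}
Let $\DD$ be a set of markers in a profinite group $G$, each of which is a marker for some open normal subgroup. For each $U\in\DD$, let $S_U$ be a component of $G/U$. Then there are $h,k\in G$ such that $\CC_U(h,k)=\{S_U\}$ for all $U\in\DD$, while $\CC_U(h,k)=\emptyset$ for all other markers $U$.
\end{lemma}

\begin{proof}
Say that $h\in G$ is \emph{correct at} the marker $U$ if either $U\in\DD$ and $\CC_U(h)$ is the $\langle h\rangle$-orbit of $S_U$, or $U\notin\DD$ and $\CC_U(h)=\emptyset$. By \eqref{eq:orbits}, it is enough to find, for each $p\in\{3,5\}$, a $p$-element that is correct at every marker. Correctness at $U$ depends only on $hU$, and the set of $p$-elements is closed. By compactness, we need only consider finitely many distinct markers $U_1,\ldots,U_n$, which we list in order of nondecreasing index.

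Suppose inductively that $h$ is a $p$-element correct at $U_1,\ldots,U_{j-1}$, beginning with $h=1$. For $i<j$ the ordering gives $U_i\not\subseteq U_j$, so the image of $U_i$ in $G/U_j$ contains $M=M_{U_j}$. If two normal subgroups have images containing $M$, then so does their intersection, because it contains their commutator subgroup and $[M,M]=M$. Hence the image of $N=\bigcap_{i<j}U_i$ contains $M$. (For $j=1$, read $N=G$.)

By Lemma \ref{lemma:adjust}, there is now an $x\in Nh$ that is correct at $U_j$ and whose image in $G/U_j$ is a $p$-element. It agrees with $h$ modulo each earlier $U_i$. The $p$-element $x_p$ has the same image as $x$ in $G/U_i$ for all $i\leq j$, so it is correct at $U_1,\ldots,U_j$.
\end{proof}

\begin{thm}
\label{thm:open}
For each $n\geq1$ there is a formula $\chi_n(x_1,\ldots,x_n;h_0,k_0,\ldots,h_n,k_n)$ in the language of groups with the following properties.
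\begin{enumerate}
\item In every profinite group $G$, and for all parameters $h_i,k_i\in G$, it defines an open subset of $G^n$.
\item If $G$ is well marked, then every open subset of $G^n$ is defined in this way. In particular, this holds when $G$ is the absolute Galois group of a Hilbertian field.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\chi_n$ say that there are a marker $U$ and a component $S$ of $G/U$ with
$$S\in\CC_U(h_0,k_0)\quad\&\quad\bigwedge_{i=1}^n S^{x_i}\in\CC_U(h_i,k_i).$$
For a fixed $U$, this condition depends only on the cosets $x_iU$. That proves (1).

For (2), an open set $O\subseteq G^n$ is the union of the boxes $c_1V\times\cdots\times c_nV$ that it contains, with $V$ open and normal. Each $V$ has finitely many boxes and infinitely many markers, and a marker for $V$ determines $V$. So we may assign distinct markers to the boxes contained in $O$, giving each box a marker $U$ for its group $V$. Let $\DD$ be the set of markers used. For each $U\in\DD$, let $c_{1,U},\ldots,c_{n,U}$ be coset representatives for its box, and choose a component $S_U$ of $G/U$.

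Apply Lemma \ref{lemma:select} to obtain $(h_0,k_0)$ selecting the components $S_U$, and again to obtain $(h_i,k_i)$ selecting the components $S_U^{c_{i,U}}$. With these parameters, $\chi_n(\vec x)$ holds exactly when some $U\in\DD$ has $S_U^{x_i}=S_U^{c_{i,U}}$ for all $i$. The stabilizer of $S_U$ is $V$, so this says that $\vec x$ lies in the box assigned to $U$.
\end{proof}

Thus, for a Hilbertian field $K$, the single formula $\neg\chi_1$ defines the subgroup $G_E$ for every algebraic extension $E$ of $K$, finite or infinite, as its four parameters vary.

\section{A sentence describing $G_K$}
\label{sec:sentence}

Theorem \ref{thm:open} lets a sentence speak about the finite quotients of $G_K$. Some care is needed, because we want the sentence to be read correctly in profinite groups that are not known to be well marked. Compactness will ensure this.

\begin{prop}
\label{prop:sentence}
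Let $G$ be well marked and recursively profinite. Then there is a sentence $\sigma$ in the language of groups such that a profinite group satisfies $\sigma$ if and only if it is topologically isomorphic to $G$.
\end{prop}

\begin{proof}
Let $H$ be any profinite group. Call a subset of $H^n$ \emph{coded} if its complement is defined by $\chi_n$ with some parameters. First-order formulas can quantify over coded sets. By Theorem \ref{thm:open}, coded sets are always closed, and in $G$ every closed set is coded.

Let $\sigma_0$ say that, for $n\leq3$, the empty subset of $H^n$ is coded, and so is the union of any coded subset with a singleton. Then $G\models\sigma_0$. If $H\models\sigma_0$, then all finite relations of arity at most $3$ are coded. Moreover, a coded relation $C$ of such arity is finite if and only if $C\setminus\{c\}$ is coded for every $c\in C$, since that condition makes the compact set $C$ discrete. So in the profinite models of $\sigma_0$ we can quantify over exactly the finite relations of arity at most $3$. Let $\sigma_1$ say that no finite set contains every element. Again $G\models\sigma_1$.

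In the profinite models of $\sigma_0\,\&\,\sigma_1$ we interpret the standard model $(\omega,+,\cdot)$ in the usual way. A number is represented by a finite subset of that size. Equality of size is witnessed by the graph of a bijection, sums by disjoint unions, and products by the graph of a bijection $X\times Y\to Z$. Every computable relation on $\omega$ is then expressed by a formula independent of $H$. We can also quantify over injective maps $\rho:\{0,\ldots,N-1\}\to H$, for variable $N$. Such a map is given by a finite linear order, with $\rho(i)$ the element having exactly $i$ predecessors.

Write $G=\varprojlim\Gamma_n$ for a computable sequence of finite groups and surjections. As $G$ is infinite, we may assume that $\Gamma_0=1$, that $|\Gamma_n|$ is strictly increasing, and that the domain of each $\Gamma_n$ is an initial segment of $\omega$. Let $N_{n,i}$ be the kernel of $\Gamma_n\to\Gamma_i$. For a set $O\subseteq H^2$ and an element $t\neq1$, call $O_t=\{x:(t,x)\in O\}$ a \emph{fiber} of $O$. Let $\sigma_2$ say that some set $O$ defined by $\chi_2$ has the following two properties.
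\begin{enumerate}
\item[(a)] Each fiber $O_t$ is a normal subgroup not containing $t$, and any two fibers are comparable under inclusion.
\item[(b)] For each $t\neq1$ there are an $n\geq1$ and an injective map $\rho:\Gamma_n\to H$ such that $\gamma\mapsto\rho(\gamma)O_t$ is an isomorphism $\Gamma_n\to H/O_t$, and the fibers containing $O_t$ are precisely the sets $\rho(N_{n,i})O_t$ for $1\leq i\leq n$.
\end{enumerate}
The previous paragraph shows that this is first-order, since the order of $\Gamma_n$, its multiplication, and the sets $N_{n,i}$ are all computable. Let $\sigma$ be $\sigma_0\,\&\,\sigma_1\,\&\,\sigma_2$.

To see that $G\models\sigma_2$, let $V_n$ be the kernel of $G\to\Gamma_n$, and take the open set
$$O=\bigcup_{n\geq1}(V_{n-1}\setminus V_n)\times V_n.$$
Its fibers are the groups $V_n$ with $n\geq1$, and any section of $G\to\Gamma_n$ serves as $\rho$.

Conversely, let $H$ be a profinite model of $\sigma$, with witness $O$. The set $O$ is open, so by (a) its fibers form a chain of open normal subgroups with trivial intersection. They have distinct finite indices and $H$ is infinite, so they can be listed as $W_1\supsetneq W_2\supsetneq\cdots$. By compactness, $H=\varprojlim H/W_k$. Apply (b) with $O_t=W_k$. Exactly $k$ fibers contain $W_k$, and the groups $N_{n,1},\ldots,N_{n,n}$ are distinct, so $n=k$. Thus for every $k$ there is an isomorphism $\Gamma_k\to H/W_k$ carrying $N_{k,i}$ onto $W_i/W_k$ for all $1\leq i\leq k$. Each such isomorphism at level $k+1$ induces one at level $k$, so they form an infinite finite-branching tree. By K\"onig's Lemma the tree has a path, and the path gives a topological isomorphism $G\to H$.
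\end{proof}

\begin{thm}
\label{thm:main}
For every infinite finitely generated field $K$, there is a sentence $\sigma_K$ in the language of groups whose profinite models are exactly the groups topologically isomorphic to $G_K$. For every infinite finitely generated field $L$,
$$G_L\equiv G_K\iff G_L\models\sigma_K\iff L\perf\cong K\perf.$$
In particular, two number fields are isomorphic if and only if their absolute Galois groups are elementarily equivalent.
\end{thm}

\begin{proof}
By Section \ref{sec:presentation}, $G_K$ is well marked and recursively profinite, so Proposition \ref{prop:sentence} supplies $\sigma_K$. If $G_L\equiv G_K$, then $G_L\models\sigma_K$. If $G_L\models\sigma_K$, then $G_L$ and $G_K$ are topologically isomorphic, and $L\perf\cong K\perf$ by Theorem \ref{thm:Pop}. Finally, an isomorphism of perfect closures extends to the algebraic closures and yields $G_L\cong G_K$.
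\end{proof}

The interpretation of arithmetic in the proof of Proposition \ref{prop:sentence} made no use of the computable presentation. It therefore also shows that the theory of $G_K$ is undecidable for every Hilbertian field $K$.

\section{Turing ideals and isomorphism}
\label{sec:ideals}

Throughout this section, $K$ and $L$ are infinite finitely generated fields, presented as in Section \ref{sec:presentation}, and $F_n$ and $\Gamma_n$ refer to the tower over $K$. For a Turing ideal $I$, put
$$\Aut_I(\Kbar/K)=\{g\in G_K:\deg(g)\in I\}.$$
When $I$ consists of the degrees $\leq\bfd$, we write $\Aut_{\bfd}(\Kbar/K)$. For $K=\Q$ these are the groups $\Aut_I(\Qbar)$ and $\Aut_{\bfd}(\Qbar)$ of \cite{Mi}. The elementarity results there assume that $I$ is a Scott ideal, in order to find paths through trees with terminal nodes. We need no such assumption, because the trees arising from Sylow theory have no terminal nodes.

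\begin{lemma}
\label{lemma:effectiveSylow}
For every Turing ideal $I$, the group $A=\Aut_I(\Kbar/K)$ is Sylow-complete in $G_K$.
\end{lemma}

\begin{proof}
Each element of $\Gamma_n$ extends to a computable automorphism, so $A$ is dense. Condition (1) of Definition \ref{defn:complete} holds because the restrictions to $F_n$ of the elements named there can be computed from $x\res F_n$.

For (2), compute Sylow $p$-subgroups $P_n\leq\Gamma_n$ recursively, taking $P_{n+1}$ to be a Sylow $p$-subgroup of the preimage of $P_n$. Then $P_{n+1}$ maps onto $P_n$. So $P=\varprojlim P_n$ is a Sylow $p$-subgroup of $G_K$ in which the computable elements are dense.

Let $R$ be a closed pro-$p$ subgroup of $G_K$, with images $R_n\leq\Gamma_n$. We claim that every $g_n\in\Gamma_n$ with $R_n^{g_n}\subseteq P_n$ has a lift $g_{n+1}\in\Gamma_{n+1}$ with $R_{n+1}^{g_{n+1}}\subseteq P_{n+1}$. Let $N$ be the kernel of $\Gamma_{n+1}\to\Gamma_n$, and let $f$ be any lift of $g_n$. Then $R_{n+1}^f$ is a $p$-subgroup of $NP_{n+1}$, in which $P_{n+1}$ is a Sylow subgroup. So it is conjugated into $P_{n+1}$ by some product $xy$ with $x\in N$ and $y\in P_{n+1}$, and hence by $x$ itself. Take $g_{n+1}=fx$. By always searching for the first suitable lift, we extend $g_n$ to an automorphism $g$ with $R^g\subseteq P$ that is computable from the sequence $(R_j)_{j\in\omega}$.

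Taking $R=\gen{y}$ and $n=0$ shows that each $p$-element $y\in A$ is conjugated into $P$ by a $y$-computable element. Next let $V$ be open and normal, take $R=P\cap V$, and fix $n$ with $G_{F_n}\subseteq V$. For $j\geq n$, the group $R_j$ consists of the elements of $P_j$ whose restrictions to $F_n$ lie in the image of $V$. So the sequence $(R_j)$ is computable. By Theorem \ref{thm:Sylow}, each coset of $V$ contains an element normalizing $R$. The restriction of that element to $F_n$ extends to a computable $g$, in the same coset, with $R^g\subseteq P$. Then $R^g\subseteq P\cap V=R$. Both groups are Sylow subgroups of $V$, so they are equal, and $g\in N_A(R)$.
\end{proof}

\begin{lemma}
\label{lemma:pair}
There are computable $h,k\in G_K$ such that no nontrivial element of $G_K$ commutes with both.
\end{lemma}

\begin{proof}
We compute integers $0=n_0<n_1<\cdots$, together with compatible $3$-elements $h_j$ and $5$-elements $k_j$ in $\Gamma_{n_j}$, beginning with $h_0=k_0=1$. Given these at stage $j$, search through the groups $\Gamma_n$ and their normal subgroups for an $n_{j+1}>n_j$ and a marker $U_j$ for $G_{F_{n_j}}$ that contains $G_{F_{n_{j+1}}}$. The search succeeds by Proposition \ref{prop:marked}. Choose a component $S_j$ of $G_K/U_j$.

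Lift $h_j$ to a $3$-element of $G_K/U_j$. By Lemma \ref{lemma:adjust}, we may multiply it by an element of $M_{U_j}$ to obtain a $3$-element $h'$ for which $\CC(h')$ is the $\langle h'\rangle$-orbit of $S_j$. This $h'$ still lifts $h_j$, since $M_{U_j}$ has trivial image in $\Gamma_{n_j}$. Lift $h'$ to a $3$-element $h_{j+1}\in\Gamma_{n_{j+1}}$. Define $k_{j+1}$ likewise.

The limits $h$ and $k$ are computable, and $\CC_{U_j}(h,k)=\{S_j\}$ for all $j$, by \eqref{eq:orbits}. An element commuting with $h$ and $k$ preserves each of these sets. It therefore stabilizes every $S_j$, and so fixes every $F_{n_j}$ pointwise.
\end{proof}

\begin{thm}
\label{thm:ideals}
Let $K$ and $L$ be infinite finitely generated fields, and let $I$ and $J$ be Turing ideals. Then
$$\Aut_I(\Kbar/K)\cong\Aut_J(\Lbar/L)\iff I=J\ \text{ and }\ K\perf\cong L\perf.$$
Moreover, every isomorphism between these groups has the form $g\mapsto\tau g\tau^{-1}$, for a field isomorphism $\tau:\Kbar\to\Lbar$ with $\tau(K\perf)=L\perf$ and $\deg(\tau)\in I$.
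\end{thm}

\begin{proof}
We begin with a remark on embeddings. Any field embedding $e_0:K\to\Lbar$ is computable, as $K$ is finitely generated. We can list its $[F_n:K]$ extensions to $F_n$, uniformly in $n$, by finding the roots in $\Lbar$ of the image of the minimal polynomial of the primitive element of $F_n$. Each of them extends further to $F_{n+1}$. So $e_0$ extends to a computable embedding of $K\sep$, and then of $\Kbar$. If $e_0$ is the restriction of an isomorphism $K\perf\to L\perf$, the result is a computable isomorphism $\Kbar\to\Lbar$ extending that isomorphism. This proves the implication from right to left.

Now let $\alpha:\Aut_I(\Kbar/K)\to\Aut_J(\Lbar/L)$ be an isomorphism. Both groups are Sylow-complete, and $G_K$ and $G_L$ have trivial Fitting subgroups. By Proposition \ref{prop:continuity}, applied to $\alpha$ and to $\alpha^{-1}$, the map $\alpha$ is an isomorphism of topological groups. It therefore extends to a topological isomorphism between the completions $G_K$ and $G_L$. Theorem \ref{thm:Pop} gives a field isomorphism $\tau$ inducing it, with $\tau(K\perf)=L\perf$.

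Take $h$ and $k$ from Lemma \ref{lemma:pair}. Consider the tree whose nodes at level $n$ are those extensions $e:F_n\to\Lbar$ of $\tau\res K$ that satisfy
$$e\circ h=\alpha(h)\circ e\qquad\text{and}\qquad e\circ k=\alpha(k)\circ e\qquad\text{on }F_n.$$
These equations can be checked on a primitive element, so the finite levels of this tree can be computed from the oracle $\alpha(h)\oplus\alpha(k)$. The restrictions of $\tau$ form a path. Any path gives an embedding of $K\sep$ extending $\tau\res K$, which must be the restriction of $\tau\circ g$ for some $g\in G_K$. The equations then say that $g$ commutes with $h$ and $k$, so $g=1$. Thus the path is unique, and so it is computable from the oracle. Hence $\deg(\tau)\in J$.

It follows that
$$\Aut_I(\Kbar/K)=\tau^{-1}\Aut_J(\Lbar/L)\,\tau=\Aut_J(\Kbar/K).$$
Finally, every Turing degree is the degree of an element of $G_K$. Indeed, each element of $\Gamma_n$ has at least two lifts to $\Gamma_{n+1}$, and we may code a set $X\subseteq\omega$ by taking the first lift if $n\in X$ and the second if not. Therefore $I=J$.
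\end{proof}

Taking $K=L=\Q$ gives the answer to Miller's question.

\begin{cor}
\label{cor:degrees}
For Turing degrees $\bfc$ and $\bfd$, the groups $\Aut_{\bfc}(\Qbar)$ and $\Aut_{\bfd}(\Qbar)$ are isomorphic if and only if $\bfc=\bfd$. For every Turing ideal $I$, every automorphism of the group $\Aut_I(\Qbar)$ is inner. \qed
\end{cor}

\section{Questions}
\label{sec:questions}

Theorem \ref{thm:main} weakens isomorphism to elementary equivalence, and Theorem \ref{thm:ideals} replaces $G_K$ by its computable part. We have not been able to make both changes at once. Does the first-order theory of the group of computable elements of $G_K$ determine $K\perf$? The obstacle lies in the discussion following Proposition \ref{prop:theta}. Without compactness, a positive formula need not define a closed set, so $\mu$ might be satisfied by parameters that do not define an open subgroup.

We have made no attempt to keep the quantifier complexity of $\sigma_K$ low. It would be interesting to know the least $n$ for which the $\Sigma_n$-theory of $G_K$ determines the number field $K$, and how much is already determined by the positive theory, which Miller showed to be $\Pi^0_1$ for $K=\Q$.

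Theorem \ref{thm:Fitting} applies to many groups having no markers at all, such as prosolvable groups with trivial Fitting subgroup. Our formulas say nothing about these. Is a number field determined by the theory of the maximal prosolvable quotient of its absolute Galois group? More generally, is every open subgroup definable with parameters in a profinite group with trivial Fitting subgroup?

\section{Appendix: results used without proof}
\label{sec:appendix}

\subsection{Profinite groups and Hilbertian fields}

The Sylow theory of profinite groups can be found in \cite[\S2.3]{RZ}. The last clause below is the Frattini argument, which follows from conjugacy within $V$.

\begin{thm}
\label{thm:Sylow}
In a profinite group $G$, every closed pro-$p$ subgroup lies in a Sylow $p$-subgroup, and all Sylow $p$-subgroups are conjugate. If $P$ is one of them and $V$ is a closed normal subgroup, then $P\cap V$ is a Sylow $p$-subgroup of $V$, and $G=N_G(P\cap V)\,V$.
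\end{thm}

We use the term \emph{Hilbertian} as in \cite[\S12.1]{FJ}. All infinite finitely generated fields are Hilbertian \cite[\S13.4]{FJ}. The only property of Hilbertian fields that we need is the following form of Hilbert's irreducibility theorem; see \cite[\S\S12.2, 13.1, and 16.1]{FJ}.

\begin{thm}
\label{thm:Hilbert}
Let $E$ be a finite separable extension of a Hilbertian field $K$, and let $f\in E[t_1,\ldots,t_n][X]$ be monic and separable in $X$. Then there is an $\vec a\in K^n$ such that $f(\vec a,X)$ is separable and its Galois group over $E$ is isomorphic to that of $f$ over $E(t_1,\ldots,t_n)$.
\end{thm}

\subsection{The anabelian theorems}

The next theorem is due to Neukirch and Uchida for number fields (see \cite[Chapter XII]{NSW}), to Uchida \cite{U} for global function fields, and to Pop \cite{P94,P00} in general. Szamuely \cite{Sz} gives an account of the proof.

\begin{thm}[Neukirch, Uchida, Pop]
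\label{thm:Pop}
Let $K$ and $L$ be infinite finitely generated fields, and let $\alpha:G_K\to G_L$ be an isomorphism of topological groups. Then there is a field isomorphism $\tau:\Kbar\to\Lbar$ with $\alpha(g)=\tau g\tau^{-1}$ for all $g\in G_K$. In particular, $\tau(K\perf)=L\perf$.
\end{thm}

A \emph{hyperbolic curve} over a number field is a smooth, geometrically connected curve whose complex points form a surface of negative Euler characteristic. The following theorem is used only in Corollary \ref{cor:curves}. It is due to Tamagawa \cite{Ta} in the affine case and to Mochizuki in general; for this form, see \cite[\S1.3]{Mo}.

\begin{thm}[Tamagawa, Mochizuki]
\label{thm:curves}
Let $X$ and $Y$ be hyperbolic curves over number fields. Every topological isomorphism $\pi_1(X)\to\pi_1(Y)$ of \'etale fundamental groups is induced, up to an inner automorphism, by an isomorphism of schemes $X\to Y$.
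\end{thm}

\subsection{Computability}
\label{subsec:computability}

A \emph{Turing ideal} is a nonempty set of Turing degrees closed downwards and under joins. We allow the set of all degrees.

A finitely generated field has a computable algebraic closure. There are algorithms for factoring polynomials over the field, and over its finite separable extensions, uniformly in their generators. From these one computes primitive elements, Galois closures, and Galois groups. See \cite[Chapter 19]{FJ}.

We also use two standard facts. Every computable relation on $\omega$ is definable in $(\omega,+,\cdot)$. And if the finite levels of a finite-branching tree can be computed from an oracle, and the tree has just one path, then that path is computable from the oracle. To find its node at level $n$, search for a level at which all nodes extend the same node of level $n$; K\"onig's Lemma guarantees that there is one.

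\end{document}
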